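\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\numberwithin{equation}{section}

\begin{document}
\title[The smoothable component on a threefold]{On the smoothable component of Hilbert schemes of points on a threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

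\begin{abstract}
For a smooth complex threefold $X$, we prove that the smoothable component of $\Hilb^n(X)$ has rational singularities if and only if $n\le 31$, and that in this range it is normal and Gorenstein. We also prove that for $n\le 31$ every other component has dimension less than $3n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, irreducible, quasi-projective threefold over $\C$, and let $\Hilb^n(X)$ be its Hilbert scheme of $n$ points. The closure of the locus of reduced subschemes is the \emph{smoothable component} $Z_n(X)$. We give it the reduced structure, so it is a variety of dimension $3n$. On a surface the corresponding variety is smooth and is the whole Hilbert scheme \cite{Fogarty}. On a threefold it is singular for $n\ge 4$, and $\Hilb^n(X)$ is irreducible for $n\le 11$ \cite{DJNT} but reducible for $n\ge 78$ \cite{Iarrobino}.

Haiman conjectured that the smoothable component is normal and Cohen--Macaulay in every dimension; see \cite[Conj.~5.2.1]{Haiman} and \cite{JRS}. For threefolds, Katz \cite{Katz} described the singularities for $n=4$. Hu \cite{Hu} proved by explicit equations that $\Hilb^n(X)$ is normal and Gorenstein for $n\le 7$ and has rational singularities for $n\le 6$, and he expected the latter for $n=7$. We know of no such result for $n\ge 8$. In the negative direction, Ercan \cite{Ercan} has shown that the isospectral cover of $Z_n(X)$ is not normal for $n\ge 96$, and Ga{\l}\k{a}zka and Micha{\l}ek \cite{GM} have shown that the smoothable component of $\Hilb^{10}(\A^9)$ is not Gorenstein. Here we determine exactly when $Z_n(X)$ has rational singularities.

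\begin{theorem}\label{main}
The variety $Z_n(X)$ has rational singularities if and only if $n\le 31$. For $n\le 31$ it is normal and Gorenstein, with canonical singularities.
\end{theorem}

In particular $Z_n(X)$ is Cohen--Macaulay for $n\le 31$, and Hu's expectation for $n=7$ is correct.

The non-smoothable schemes of \cite{Iarrobino} are found by exhibiting families of dimension at least $3n$. Our second theorem shows that no such family exists below length $32$.

\begin{theorem}\label{dimension}
For $n\le 31$, every irreducible component of $\Hilb^n(X)$ other than $Z_n(X)$ has dimension less than $3n$. In particular $\dim\Hilb^n(X)=3n$.
\end{theorem}

The proofs use no equations for $Z_n(X)$. Each standard chart carries a natural rational $3n$-form, and both theorems follow once this form is locally square integrable. That step uses the vanishing cycles of the potential $\operatorname{tr}A_1[A_2,A_3]$, which were studied on the Hilbert scheme in \cite{DS, BBS}. To test integrability we pass a quartic surface through the $n$ points. The question then becomes the integrability, over all quartics, of the $n$-th power of the volume of a K3 surface. We control this power by a Borcherds product, whose relation to pointed K3 surfaces appears in work of Ma \cite{Ma}, and by volume estimates of the kind used by Benoist and Kobayashi \cite{BK}. The failure at $32$ reflects the fact that the degrees of the first $32$ monomials in three variables add up to $93=3\cdot 31$. Scala \cite{Scala} used a similar count for the isospectral Hilbert scheme of a surface.

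\section{Preliminaries}

We write $\lesssim$ for an inequality up to a positive constant factor. A rational form $\theta$ of top degree on a variety $Y$ defines a measure $|\theta|^2$. For a resolution $\pi:\tilde Y\to Y$ put $\cK_Y=\pi_*\omega_{\tilde Y}$. The sections of $\cK_Y$ are the rational forms $\theta$ for which $|\theta|^2$ is locally finite, and $\cK_Y$ is a module over the normalization of $\cO_Y$. If $Y$ has rational singularities, then $Y$ is normal and $\cK_Y=\omega_Y$. Conversely, if $Y$ is normal and $\cK_Y$ is invertible, then $\cK_Y=\omega_Y$ and $Y$ has canonical singularities. These are rational by \cite{Elkik}, and $Y$ is then Gorenstein.

Put $H_n=\Hilb^n(\A^3)$ and $Z_n=Z_n(\A^3)$. If the connected components of $\xi\subset X$ have lengths $n_i$, the analytic germ of $\Hilb^n(X)$ at $\xi$ is a product of germs of the $H_{n_i}$, compatibly with smoothable components.

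Let $B$ be a set of $n$ monomials in three variables, closed under division. The subschemes $\xi$ for which $B$ is a basis of $\cO_\xi$ form an affine open set $U_B\subset H_n$, and these sets cover $H_n$ \cite[Ch.~18]{MS}. Put $Z_B=Z_n\cap U_B$. For $\bp=(p_1,\dots,p_n)\in(\C^3)^n$ and any set $C$ of $n$ monomials, let $\Delta_C(\bp)=\det(m(p_i))_{i,\,m\in C}$. The ratios $\Delta_C/\Delta_B$ are regular on $Z_B$. Since $d\bp=d^3p_1\wedge\dots\wedge d^3p_n$ and $\Delta_B$ are both alternating,
\[
\omega_B=d\bp/\Delta_B
\]
is a rational $3n$-form on $Z_B$.

We next recall some facts on vanishing cycles. Let $M$ be a smooth variety with a volume form $dm$, and let $f$ be a regular function that vanishes on its critical locus. Let $\mathcal E=\bigoplus_{j\ge 0}\cO_M\,\partial_t^j\delta$ be the direct image of $\cO_M$ under the graph of $f$, and let $F_p\mathcal E$ be the sum of the terms with $j\le p$. Index the $V$-filtration so that $\partial_tt-\alpha$ is nilpotent on $\gr_V^\alpha$. Put $\cM=\gr_V^0\mathcal E$, with the induced filtration $F$, and view it as a right $\mathcal D$-module by means of $dm$.

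\begin{proposition}[\cite{SaitoMHM, SaitoK, SaitoV, MP, DM}]\label{hodge}\hfill
\begin{enumerate}
\item Up to a shift of $F$, the pair $(\cM,F)$ underlies a mixed Hodge module. Each $\gr^W_w\cM$ is a direct sum of pure Hodge modules with irreducible strict supports. If such a summand has strict support $Y$ and generically a trivial local system of rank one, then its lowest nonzero Hodge piece is $\cK_Y$.
\item Suppose that $f=x_1y_1+\dots+x_ry_r$ in local analytic coordinates, with $r\ge1$. Then $F_{r-1}\mathcal E\subset V^{>0}$ and $F_r\mathcal E\subset V^0$. The module $\cM$ is pure, of a weight depending only on $\dim M$, and it comes from a local system of rank one on $\{x=y=0\}$. The class of $\partial_t^r\delta$ is $\sigma\otimes e$, where $e$ is a nonzero flat section and
\[
\sigma=\bigl(dm/dx\,dy\bigr)\big|_{x=y=0}.
\]
\item If $\sum_{j\le r}g_j\partial_t^j\delta\in V^0$ and $g_r$ does not vanish at a point, then the minimal exponent of $f$ at that point is at least $r$.
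\item At a general point of a component of codimension $c$ of the critical locus, the minimal exponent is at most $c/2$. If equality holds, then near that point $f$ is a nondegenerate quadratic form in $c$ of the coordinates.
\end{enumerate}
\end{proposition}

Part (3) is the description of the minimal exponent by the microlocal $V$-filtration. Part (4) is the corresponding statement for isolated singularities, applied to a general transversal slice. In (2), the form $\sigma$ depends up to sign only on $dm$ and the Hessian of $f$.

Let $Q$ be the $35$-dimensional space of quartic forms in four variables. For a smooth $G\in Q$, let $\omega_G$ be the residue $2$-form on the K3 surface $\{G=0\}$, and put
\[
\vol(G)=\int_{\{G=0\}}|\omega_G|^2 .
\]
For $g\in\GL_4$ acting on $Q=S^4\C^4$ we have $\vol(gG)=|\det g|^{-2}\vol(G)$. Put $\bar Q=Q/\!/\SL_4$, an affine cone of dimension $20$. Contracting the linear volume form $dG$ with a basis of $\mathfrak{sl}_4$ gives a rational $20$-form $\nu$ on $\bar Q$, homogeneous of degree $35$.

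Let $\Lambda$ be the primitive lattice of quartic K3 surfaces and $\Gamma$ the monodromy group. Let $\mathbb D\subset\Lambda\otimes\C$ be the punctured affine cone over the period domain. A modular form of weight $e$ is a function on $\mathbb D$ that is homogeneous of degree $-e$. Write $\cH_n,\cH_h,\cH_u$ for the nodal, hyperelliptic and unigonal hyperplane arrangements in $\mathbb D$.

\begin{proposition}[\cite{Looijenga, LO, GHS}]\label{periods}\hfill
\begin{enumerate}
\item The period of $\omega_G$ identifies the $\SL_4$-orbits of quartics having at most rational double points with $\Gamma\backslash(\mathbb D\setminus(\cH_h\cup\cH_u))$. The smooth quartics correspond to the complement of $\cH_n$, and $\vol(G)$ is a constant multiple of $(\omega_G,\bar\omega_G)$.
\item An $\SL_4$-invariant polynomial of degree $e$ becomes a meromorphic modular form of weight $e$. Its only poles are along $\cH_h\cup\cH_u$, and they have order at most $e$.
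\item There is a cusp form $\Phi$ of weight $54$ and character $\det$ with divisor $\cH_n+14\cH_h+78\cH_u$.
\end{enumerate}
\end{proposition}

In \cite{LO}, statements (2) and (3) appear on the modular variety, over which $\mathbb D$ is ramified along all three arrangements. There the GIT polarization is $\lambda+\frac12(H_h+H_u)$, and $108\lambda=H_n+14H_h+78H_u$. The form $\Phi$ is the quasi-pullback of Borcherds' $\Phi_{12}$ along $\Lambda\oplus D_7\subset II_{2,26}$, and it is cuspidal by \cite[\S6]{GHS}.

We also need two standard estimates; compare \cite{BK}. Let a connected complex reductive group $H$ act linearly on a space $L$. For $w$ in a real Cartan subspace put $\rho_L(w)=\sum_\chi\max(\chi(w),0)$, where $\chi$ runs over the weights of $L$ with multiplicity. Write $h=k e^w k'$ in the Cartan decomposition, with $w$ dominant. For bounded sets $C,C'\subset L$ we then have
\begin{equation}\label{cartan}
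\meas(C\cap h^{-1}C')\lesssim e^{-2\rho_L(w)},\qquad dh\lesssim e^{2\rho_{\mathfrak h}(w)}\,dk\,dw\,dk',
\end{equation}
where $dh$ is Haar measure. Note that $\rho_{\mathfrak h}$ is the sum of the positive roots.

\begin{lemma}\label{sections}
There is a dense open set $Q'$ of smooth ternary quartics with the following property. If $G\in Q$ is not a cone and its restriction to some plane lies in $Q'$, then $G$ has finite stabilizer in $\SL_4$.
\end{lemma}

\begin{proof}
Consider pairs $(G,\Pi)$ in which $G$ is not a cone, the section by the plane $\Pi$ is smooth, and some nonzero $A\in\mathfrak{sl}_4$ kills $G$. We must show that these sections are not dense in the $6$-dimensional moduli space of plane quartics. We may assume that $A$ is nilpotent or semisimple. Up to conjugation there are only finitely many kernels $K=\ker A\subset Q$, so we fix $A$.

Let $N\subset\GL_4$ be the stabilizer of the line $\C A$. A connected group fixing $(G,\Pi)$ acts trivially on the section, and hence on the subspace of $\C^4$ over $\Pi$. Its Lie algebra therefore consists of operators $\ell\,\partial_a$, where $\ell$ is an equation of $\Pi$. This Lie algebra is zero because $G$ is not a cone. So $N$ acts on our pairs with finite stabilizers, and the sections have at most $\dim K+3-\dim N$ moduli.

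For nilpotent $A$ of Jordan type $(4)$, $(3,1)$, $(2,2)$, the pair $(\dim K,\dim N)$ is $(5,5)$, $(9,7)$, $(9,9)$ respectively. Each gives at most $5$ moduli. Type $(2,1,1)$ kills only cones.

Now let $A$ be diagonal in coordinates $x,y,z,u$. If its eigenvalues are distinct, then conjugates of multiples of $A$ converge to a regular nilpotent. Hence $\dim K\le5$, while $\dim N\ge4$. For eigenvalues $(a,a,-a,-a)$ we have $\dim K=9$ and $\dim N\ge 8$. For $(a,a,a,-3a)$ the form $G$ is divisible by $u$, which is impossible.

There remains $(a,a,b,c)$ with $a,b,c$ distinct. The exponents $(i,j)$ of $z$ and $u$ that occur in $G$ lie on the line $(b-a)(i-1)+(c-a)(j-1)=0$. As $G$ is irreducible, this line contains lattice points $(i,0)$ and $(0,j)$ with $i,j\ge0$. If it misses the origin, then $1/i+1/j=1$, which forces $b=c$. So the line is $i=j$, and
\[
G=F_4(x,y)+F_2(x,y)\,zu+F_0\,z^2u^2 .
\]
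A general plane $\ell(x,y)+\beta z+\gamma u=0$ is preserved by the involution $(z,u)\mapsto(\gamma u/\beta,\beta z/\gamma)$, which fixes $G$ and acts nontrivially on the plane. So a general section in this family has a nontrivial automorphism, whereas a general plane quartic has none.
\end{proof}

\section{Proofs}

We first bound the sheaf $\cK_{Z_B}$ from above, for every $n$.

\begin{proposition}\label{upper}
$\cK_{Z_B}\subset\cO_{Z_B}\cdot\omega_B$.
\end{proposition}

\begin{proof}
We may assume $n\ge2$. For $(A_1,A_2,A_3,v)\in\mathfrak{gl}_n^3\times\C^n$, let $h$ be the matrix with columns $A_1^iA_2^jA_3^kv$, where $x^iy^jz^k$ runs over $B$. Let $M$ be the open set on which $h$ is invertible, with its linear volume form $dm$, and put $f=\operatorname{tr}A_1[A_2,A_3]$. The critical locus of $f$ is the scheme of commuting triples in $M$. It is isomorphic to $\GL_n\times U_B$, the first projection being $h$. Its component $Y=\GL_n\times Z_B$ has codimension $2r$, where $r=n^2-n$.

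Let $Y^\circ\subset Y$ be the open set over the reduced subschemes. It has an \'etale cover by pairs $(g,\bp)$, given by $A=g\operatorname{diag}(\bp)g^{-1}$ and $v=g\cdot(1,\dots,1)^T$. Let $a_{ij}\in\C^3$ be the vector of the $(i,j)$ entries of the three matrices. Then $3f=\sum_{i,j,l}\det(a_{ij},a_{jl},a_{li})$. So at a point $(1,\bp)$ the quadratic part of $f$ is
\[
\sum_{i<j}\det(p_i-p_j,\ a_{ij},\ a_{ji}).
\]
For each $i<j$, complete $e_0=p_i-p_j$ to a basis $e_0,e_1,e_2$ of determinant $1$, and write
\[
a_{ij}=se_0+x_1e_1+x_2e_2,\qquad a_{ji}=s'e_0+y_1e_1+y_2e_2 .
\]
The corresponding summand is $x_1y_2-x_2y_1$. Thus the Hessian has rank $2r$, and Proposition \ref{hodge}(2) applies along $Y^\circ$.

On the tangent space of $Y^\circ$ at $(1,\bp)$ we have $ds=-dg_{ij}$, $ds'=dg_{ji}$, $da_{ii}=dp_i$ and $dv_i=\sum_jdg_{ij}$. Hence $\sigma=\pm\, d\bp\wedge\bigwedge dg_{ij}$ at that point. The group $\GL_n$ preserves $f$ and multiplies $dm$ by the determinant. Therefore $\sigma=\pm\det(g)\,d\bp\wedge\kappa(g)$ everywhere, where $\kappa$ is the invariant volume form of $\GL_n$. Since $h=g\cdot(m(p_i))_{i,\,m\in B}$, this says that
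\begin{equation}\label{sigma}
\sigma=\pm\det(h)\,\kappa(h)\wedge\omega_B .
\end{equation}

Fix the sign in (\ref{sigma}). Both $\sigma$ and the class of $\partial_t^r\delta$ are then single valued on $Y^\circ$, so the local system of Proposition \ref{hodge}(2) is trivial. Let $w$ be the weight of $\cM$ along $Y^\circ$, and let $\cN$ be the summand of $\gr^W_w\cM$ with strict support $Y$. By Proposition \ref{hodge}(1), $F_r\cN=\cK_Y$. So every local section $\theta$ of $\cK_Y$ is the image of an element
\begin{equation}\label{lift}
\sum_{j\le r}g_j\,\partial_t^j\delta\in V^0\mathcal E,\qquad g_j\in\cO_M,
\end{equation}
whose class lies in $W_w\cM$. Near $Y^\circ$ the terms with $j<r$ lie in $V^{>0}$, so $\theta=g_r\sigma$. Thus $\cK_Y\subset\cO_Y\cdot\sigma$, and the proposition follows from (\ref{sigma}).
\end{proof}

The reverse inclusion for $n\le31$ will come from the next estimate.

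\begin{proposition}\label{integrable}\hfill
\begin{enumerate}
\item $\vol^{32}$ is integrable near every quartic with finite stabilizer in $\SL_4$.
\item $\vol^{31}$ is locally integrable on $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work first on $\bar Q$, then on the semistable locus, and finally on all of $Q$.

\medskip
\textbf{Claim A}: Let $K\subset\bar Q$ be compact. Then $\int_K\vol^c|\nu|^2$ is finite for $0\le c<35$. If $0\notin K$, it is finite for $0\le c<49$.

\begin{proof}[Proof of Claim A]
The measure $\vol^c|\nu|^2$ is multiplied by $|t|^{70-2c}$ under $G\mapsto tG$. So the first assertion follows from the second by summing over dyadic shells. Assume $0\notin K$.

Let $\eta$ be the residue $20$-form of the quadric cone containing $\mathbb D$ in $\Lambda\otimes\C=\C^{21}$. It has degree $19$ in the period, hence degree $-19$ in $G$. By the local Torelli theorem and Proposition \ref{periods}, both $(\nu/\eta)^2$ and $\Phi^2$ are nowhere vanishing regular functions on the complement of the discriminant in $Q$. Both have degree $108$. The discriminant is irreducible, so they are proportional. Thus, up to a constant,
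\begin{equation}\label{base}
\vol^c|\nu|^2=\bigl(|\Phi|^2\vol^{c+19}\bigr)\cdot\vol^{-19}|\eta|^2 .
\end{equation}

Choose invariants $P_1,\dots,P_m$ of one degree $e$ with no common zero on $K$. The measure $\vol^{-19}|\eta|^2$ is invariant under $\C^*$ and under the real orthogonal group. It is therefore the product of Haar measure on $\C^*$ and the invariant measure on the modular variety, which has finite volume. Since $\max|P_j|$ is bounded above and below on $K$, the set $K$ has finite mass for this measure.

By Proposition \ref{periods} and Koecher's principle, $\Phi^eP_j^{14}$ is a holomorphic modular form of weight $68e$. So $\Phi\cdot(\Phi^eP_j^{14})^N$ is a cusp form for every $N\ge1$. Its Petersson norm
\[
|\Phi|^{2(eN+1)}\,|P_j|^{28N}\vol^{68eN+54}
\]
is therefore bounded. It follows that $|\Phi|^2\vol^a$ is bounded on $K$ for $a=(68eN+54)/(eN+1)$, and these values of $a$ tend to $68$. The function $|\Phi|^2$ is itself bounded on $K$, being the absolute value of a multiple of the discriminant. Hence $|\Phi|^2\vol^a$ is bounded on $K$ for all $0\le a<68$. Now use (\ref{base}).
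\end{proof}

Let $G_0\in Q$ have reductive stabilizer in $\SL_4$, with identity component $H$. Let $L$ be an $H$-stable complement to $\mathfrak{sl}_4\cdot G_0$ in $Q$, and let $\B\subset L$ be a small ball about $0$. The map $(g,x)\mapsto g(G_0+x)$ is a submersion at $(1,0)$. So $\vol^c$ is integrable near $G_0$ as soon as $\vol(G_0+x)^c$ is integrable on $\B$.

The group $H$ preserves the linear volume form $dx$ of $L$ and has finite general stabilizers. Let $T$ be a variety parametrizing the general $H$-orbits in $L$. Let $\nu_L$ be the form on $T$ obtained by contracting $dx$ with a basis of $\mathfrak h$. The map $T\to\bar Q$ induced by $x\mapsto G_0+x$ is generically finite. The pullback of $\nu$ is $j\,\nu_L$, where $j$ is the Jacobian of the slice, an $H$-invariant polynomial with $j(0)\ne0$. Let $T_\B$ be the set of orbits that meet $\B$. Claim A gives
\begin{equation}\label{slice}
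\int_{T_\B}\vol^c|\nu_L|^2<\infty
\end{equation}
for $0\le c<35$, and for $0\le c<49$ if $G_0$ is semistable. Taking $H$ trivial proves (1).

\medskip
\textbf{Claim B}: $\vol^{44}$ is locally integrable on the semistable locus of $Q$.

\begin{proof}[Proof of Claim B]
The set of points near which $\vol^{44}$ is integrable is open and $\SL_4$-invariant. So it is enough to treat $G_0\neq0$ with closed orbit. Its stabilizer is reductive, and we use the notation above. We first show that
\begin{equation}\label{ten}
\rho_L\ge10\,\rho_{\mathfrak h}.
\end{equation}

This is clear if $H$ is a torus. Otherwise $\mathfrak h$ contains a copy of $\mathfrak{sl}_2$. Write $R_m$ for its irreducible representation of highest weight $m$. There are four possible actions on $\C^4$. If $\C^4=R_1\oplus R_0^2$, the invariant quartics are binary forms, which are unstable.

If $\C^4=R_1^2$, then $G_0$ is the square of a nondegenerate quadric and $H=\mathrm{SO}_4$. The module $R_4\boxtimes R_4$ occurs in $Q$ but not in $\mathfrak{sl}_4$, so it occurs in $L$. Its weights are $i\alpha+j\beta$ with $|i|,|j|\le2$, where $\alpha,\beta$ are the positive roots. Those with $i+j>0$ add up to $10(\alpha+\beta)$, which gives (\ref{ten}).

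Suppose that neither of these two actions occurs. Every semisimple subalgebra of $\mathfrak{sl}_4$ of rank at least two contains an $\mathfrak{sl}_2$ acting in one of those ways. So $[\mathfrak h,\mathfrak h]=\mathfrak{sl}_2$, and $\C^4$ is $R_3$ or $R_2\oplus R_0$. In the first case the centralizer of $\mathfrak{sl}_2$ is finite. In the second its identity component is $\C^*$, which acts on the invariants $q^2,qu^2,u^4$ with nonzero weights; here $q$ is the invariant quadric of $R_2$ and $u$ spans $R_0$. Thus $\mathfrak h=\mathfrak{sl}_2$ in both cases. The module $R_{12}$, respectively $R_8$, occurs in $Q$ but not in $\mathfrak{sl}_4$. Hence $\rho_L$ is at least $1+2+3+4$ times the positive root, and (\ref{ten}) is proved.

We also have $\rho_L(w)>0$ for $w\neq0$, because the weights of $L$ add up to zero and $H$ acts with finite kernel.

Let $O(x)$ be the Haar measure of $\{h\in H: hx\in\B\}$. For an $H$-invariant function $\phi\ge0$, the integral $\int_\B\phi\,|dx|^2$ is a fixed multiple of $\int_{T_\B}\phi\,O\,|\nu_L|^2$. Using this twice, together with H\"older's inequality, we get
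\[
\int_\B\vol^{44}|dx|^2\lesssim
\Bigl(\int_{T_\B}\vol^{440/9}|\nu_L|^2\Bigr)^{9/10}
\Bigl(\int_\B O^9\,|dx|^2\Bigr)^{1/10}.
\]
The first factor is finite by (\ref{slice}), since $440/9<49$. For the second, Minkowski's inequality and (\ref{cartan}) give
\[
\|O\|_{L^9(\B)}\le\int_H\meas(\B\cap h^{-1}\B)^{1/9}\,dh
\lesssim\int e^{2\rho_{\mathfrak h}(w)-\frac29\rho_L(w)}\,dw .
\]
By (\ref{ten}) the exponent is at most $-\rho_L(w)/45$, so the integral converges.
\end{proof}

We now prove (2). Give $Q$ a $\mathrm U(4)$-invariant norm, and let $\B$ now denote a ball about $0$ in $Q$. Let $C_0$ be the set of unit vectors that have minimal length in their $\SL_4$-orbits. It is a compact set of semistable quartics. It meets the $\GL_4$-orbit of every smooth quartic, because smooth quartics have closed $\SL_4$-orbits. Put $C=\Omega C_0$, where $\Omega$ is a compact neighborhood of $1$ in $\GL_4$.

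For smooth $G$, the set $\{g: g^{-1}G\in C\}$ contains a translate of $\Omega^{-1}$, so its Haar measure is bounded below. The determinant of $g$ on $Q$ is $(\det g)^{35}$. Therefore
\[
\int_\B\vol^{31}\lesssim\int_{\GL_4}|\det g|^{70-62}\Bigl(\int_{C\cap g^{-1}\B}\vol^{31}\Bigr)dg .
\]
By Claim B and H\"older's inequality, the inner integral is $\lesssim\meas(C\cap g^{-1}\B)^{13/44}$. The sum of the positive roots of $\GL_4$ is $(3,1,-1,-3)$. So (\ref{cartan}) bounds the right hand side by a multiple of
\[
\int_{w_1\ge w_2\ge w_3\ge w_4}e^{2\psi(w)}\,dw,\qquad
\psi(w)=7w_1+5w_2+3w_3+w_4-\tfrac{13}{44}\rho_Q(w).
\]
The exponent vectors of the fourteen monomials
\begin{gather*}
x^4,\quad x^3y,\quad x^3z,\quad x^3u,\quad x^2y^2,\quad x^2yz,\quad x^2z^2,\\
x^2yu,\quad xy^3,\quad xy^2z,\quad xyz^2,\quad xy^2u,\quad y^4,\quad y^3z
\end{gather*}
add up to $(25,20,8,3)$. Hence, for dominant $w$,
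\begin{align*}
2\rho_Q(w)&\ge50w_1+40w_2+16w_3+6w_4\\
&=7(7w_1+5w_2+3w_3+w_4)+(w_1-w_4)+5(w_2-w_3).
\end{align*}
It follows that $\psi\le(\frac27-\frac{13}{44})\rho_Q$, and $\frac27<\frac{13}{44}$. So $\psi(w)<0$ when $\rho_Q(w)>0$. If $\rho_Q(w)=0$ and $w\neq0$, then all $w_i\le0$, and again $\psi(w)<0$. As $\psi$ is continuous and positively homogeneous, the integral converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Identify $Q$ with the space of polynomials of degree at most $4$ on $\C^3$. For $n\le32$, let $I_n\subset Q\times(\C^3)^n$ be the closure of the set of pairs $(G,\bp)$ with $G$ smooth and $G(p_i)=0$ for all $i$. It carries the form
\[
\Theta=\operatorname{Res}\frac{dG\wedge d\bp}{G(p_1)\cdots G(p_n)} .
\]
Integrating along the fibres over $Q$ gives, for measurable $C\subset Q$ and up to a constant,
\begin{equation}\label{fubini}
\int_{G\in C}|\Theta|^2=\int_C\vol^n .
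\end{equation}

General points of a smooth quartic, at most $34$ in number, impose independent conditions on quartics. So $I_n$ is generically a vector bundle over $(\C^3)^n$, whose fibre is the kernel of the evaluation map $Q\to\C^n$. Let $\B$ be the unit ball of the norm in which the monomials are orthonormal. Integrating along these fibres and using the Cauchy--Binet formula gives, up to a constant,
\begin{equation}\label{binet}
\int_{G\in\B}|\Theta|^2=\int_{(\C^3)^n}\frac{|d\bp|^2}{\sum_{B'}|\Delta_{B'}|^2},
\end{equation}
where $B'$ runs over the sets of $n$ monomials of degree at most $4$.

Let $n\le31$. By (\ref{fubini}) and Proposition \ref{integrable}(2), the integral (\ref{binet}) is finite. On a compact subset of $Z_B$ we have $\sum_{B'}|\Delta_{B'}|^2\lesssim|\Delta_B|^2$, because the ratios $\Delta_{B'}/\Delta_B$ are regular. Thus $|\omega_B|^2$ is locally finite on $Z_B$. With Proposition \ref{upper} we obtain
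\begin{equation}\label{equal}
\cK_{Z_B}=\cO_{Z_B}\cdot\omega_B\qquad(n\le31).
\end{equation}
The left hand side is a module over the normalization of $\cO_{Z_B}$, so $Z_B$ is normal. Since $\cK_{Z_B}$ is invertible, $Z_B$ is Gorenstein with canonical, hence rational, singularities. These properties pass to products, so they hold for $Z_n(X)$.

For the converse it suffices to show that $Z_{32}$ does not have rational singularities. Indeed, its non-rational locus is closed and stable under homotheties. If nonempty, it therefore contains a scheme supported at the origin. Placing this scheme in $X$ and adding $n-32$ distinct points gives a non-rational point of $Z_n(X)$ for every $n\ge32$.

Suppose then that $Z_{32}$ has rational singularities. Let $B$ consist of the $20$ monomials of degree at most $3$ and $12$ of the monomials of degree $4$. Call the other three quartic monomials $m_1,m_2,m_3$. The ideal of each $\xi\in Z_B$ contains a unique element $G_j(\xi)$ of $m_j+\operatorname{span}B$, for $j=1,2,3$. The leading forms of these three polynomials define a morphism $\tau:Z_B\to\A^{36}$.

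The map $\tau$ is dominant. To see this, take three general polynomials in $m_j+\operatorname{span}B$. They cut out $64$ reduced points, with none at infinity, and they span the quartics through these points. So $B$ is linearly independent on the $64$ points, and some $32$ of them form a point of $Z_B$.

The group $\mathcal G$ of maps $p\mapsto tp+b$ preserves $Z_B$ and $\tau$. Write $Z_B=Z^0\times\C^3$, where $Z^0$ consists of the schemes with barycenter $0$, and write $\omega_B=\omega^0\wedge db$. We have $\dim Z^0=93$ and $\deg\Delta_B=3+12+30+48=93$. Hence $\omega^0$ is invariant under the homotheties $\C^*$.

The coordinate ring of $Z_B$ is generated by the coefficients that express monomials $m\notin B$ in the basis $B$. They have nonnegative weights, since $\deg m\ge4$. So the action of $\C^*$ extends to a morphism $\C\times Z^0\to Z^0$. A fixed point is a homogeneous ideal, which is determined by its image under $\tau$. Thus the fixed locus has dimension at most $36$.

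\medskip
\textbf{Claim C}: $\omega^0$ has no pole along a prime divisor $D\subset Z^0$ that dominates $\A^{36}$.

\begin{proof}[Proof of Claim C]
Put $E=Z^0\times\C^3$, with $\C^*$ acting on the first factor. For $x=(\xi,a)\in E$ put $G_x=\sum a_jG_j(\xi)$. Let $(t,b)\in\mathcal G$ act on $Q$ by $G\mapsto t^4G((p-b)/t)$. This action preserves leading forms, and $(t,b)G_x=(1,b)G_{tx}$. The map $(x,b)\mapsto((1,b)G_x,\ \xi+b)$ identifies $E\times\C^3$ birationally with $I_{32}/\mathfrak S_{32}$, and under it $\Theta=\pm\,\omega^0\wedge da\wedge db$.

Let $x_0$ be a general point of $D\times\C^3$. It is not fixed by $\C^*$, and the leading form of $G_{x_0}$ lies in the set $Q'$ of Lemma \ref{sections}. So $x_0$ has a neighborhood $N$ with two properties. First, the leading forms of the $G_x$, for $x\in N$, lie in a compact set $K\subset Q'$. Second, $1\le|\varphi|\le2$ on $N$ for some regular function $\varphi$ on $Z^0$ that is homogeneous of nonzero weight.

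Let $C_0$ be the set of $G=F_4+F_3+\dots+F_0$, with $F_i$ homogeneous of degree $i$, that satisfy three conditions: $F_4\in K$, the cubic $F_3$ is orthogonal to the partial derivatives of $F_4$, and $\max_{i\le3}\|F_i\|=1$. The partial derivatives of $F_4$ are linearly independent, and a cone with leading form $F_4$ is a translate of $F_4$. It follows that $C_0$ is compact and contains no cone. Moreover, every $G$ that has leading form in $K$ and is not a cone can be moved into $C_0$ by $\mathcal G$.

Put $C=\Omega C_0$, where $\Omega$ is a compact neighborhood of $1$ in $\mathcal G$. By Lemma \ref{sections} and Proposition \ref{integrable}(1), the integral $\int_C\vol^{32}$ is finite.

For almost all $x\in N$ the quartic $G_x$ is smooth. The set $\{\gamma:\gamma G_x\in C\}$ then contains a right translate of $\Omega$. So its mass for the right invariant measure $|dt/t|^2|db|^2$ is bounded below. Hence
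\begin{align*}
\int_N|\omega^0\wedge da|^2
&\lesssim\int_N\int_{\mathcal G}1_C\bigl((1,b)G_{tx}\bigr)\,|dt/t|^2\,|db|^2\,|\omega^0\wedge da|^2\\
&\lesssim\int_{G\in C}|\Theta|^2 .
\end{align*}
For the second inequality, substitute $y=tx$. This preserves $\omega^0\wedge da$, and for fixed $y$ the condition $1\le|\varphi(t^{-1}y)|\le2$ confines $t$ to an annulus of bounded modulus. The last integral is finite by (\ref{fubini}). So $\omega^0$ is square integrable near a general point of $D$, and it has no pole there.
\end{proof}

By Claim C there is a dense open set $S\subset\A^{36}$ such that $\omega^0$ has no polar divisor in $Z^0_S=Z^0\cap\tau^{-1}(S)$. As $Z^0$ has rational singularities, $|\omega^0|^2$ is locally finite on $Z^0_S$.

Choose a small closed ball $N$ in the smooth locus of $Z^0_S$ on which $1\le|\varphi|\le2$, for some homogeneous function $\varphi$ of nonzero weight. The set $\{t\xi: |t|\le1,\ \xi\in N\}$ is compact and lies in $Z^0_S$. It contains the pairwise disjoint sets $3^{-k}N$ for $k\ge0$. These all have the same positive mass, because $\omega^0$ is invariant under $\C^*$. This is a contradiction.
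\end{proof}

\begin{remark}
Theorem \ref{main} concerns the smoothable component with its reduced structure. We do not decide whether $\Hilb^n(X)$ is irreducible for $12\le n\le31$. Nor do we decide whether $Z_{32}(X)$ is normal or Cohen--Macaulay.
\end{remark}

\begin{proof}[Proof of Theorem \ref{dimension}]
By the local product structure we may assume that $X=\A^3$. Let $Z'\neq Z_n$ be a component of $H_n$, where $2\le n\le31$. It is closed and torus invariant, so it contains a monomial ideal. Monomial ideals are smoothable \cite[Ch.~18]{MS}, so $Z'$ meets $Z_n$ in some chart $U_B$.

We use the notation of the proof of Proposition \ref{upper}. Put $Y'=\GL_n\times(Z'\cap U_B)$, and choose $y_0\in Y\cap Y'$. By (\ref{sigma}) and (\ref{equal}), $\sigma$ is a section of $\cK_Y$. Near $y_0$, lift it to an element (\ref{lift}) whose class $s$ lies in $W_w\cM$. Then $g_r|_Y=1$. So $g_r$ does not vanish at $y_0$, nor at a general point $y\in Y'$. Parts (3) and (4) of Proposition \ref{hodge} give $\operatorname{codim}Y'\ge2r$, which means $\dim Z'\le3n$.

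Suppose that equality holds. By Proposition \ref{hodge}(4), the function $f$ has near $y$ the form considered in Proposition \ref{hodge}(2), with the same $r$. So near $y$ the module $\cM$ is pure of weight $w$, and $s$ is the class of $g_r\partial_t^r\delta$, which is nonzero. But the image of $s$ in $\gr^W_w\cM$ lies in $\cN$, which is supported on $Y$, and $y\notin Y$. This contradiction shows that $\dim Z'<3n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBS} K. Behrend, J. Bryan and B. Szendr\H{o}i, \emph{Motivic degree zero Donaldson--Thomas invariants}, Invent. Math. \textbf{192} (2013).

\bibitem{BK} Y. Benoist and T. Kobayashi, \emph{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem{DS} A. Dimca and B. Szendr\H{o}i, \emph{The Milnor fibre of the Pfaffian and the Hilbert scheme of four points on $\C^3$}, Math. Res. Lett. \textbf{16} (2009).

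\bibitem{DM} B. Dirks and M. Musta\c{t}\u{a}, \emph{Minimal exponents of hyperplane sections: a conjecture of Teissier}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem{DJNT} T. Douvropoulos, J. Jelisiejew, B. I. U. N{\o}dland and Z. Teitler, \emph{The Hilbert scheme of 11 points in $\C^3$ is irreducible}, Combinatorial algebraic geometry, Fields Inst. Commun. \textbf{80}, 2017.

\bibitem{Elkik} R. Elkik, \emph{Rationalit\'e des singularit\'es canoniques}, Invent. Math. \textbf{64} (1981).

\bibitem{Ercan} E. Ercan, \emph{Counterexamples to Haiman's conjectures in every dimension greater than two}, arXiv:2611.41207.

\bibitem{Fogarty} J. Fogarty, \emph{Algebraic families on an algebraic surface}, Amer. J. Math. \textbf{90} (1968).

\bibitem{GM} M. Ga{\l}\k{a}zka and M. Micha{\l}ek, \emph{Non-Gorenstein singularities of the smoothable component of the Hilbert scheme}, arXiv:2612.28277.

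\bibitem{GHS} V. Gritsenko, K. Hulek and G. K. Sankaran, \emph{The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. \textbf{169} (2007).

\bibitem{Haiman} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem{Hu} X. Hu, \emph{On singular Hilbert schemes of points: local structures and tautological sheaves}, \'Epijournal G\'eom. Alg\'ebrique \textbf{9} (2025), Article 15.

\bibitem{Iarrobino} A. Iarrobino, \emph{Compressed algebras: Artin algebras having given socle degrees and maximal length}, Trans. Amer. Math. Soc. \textbf{285} (1984).

\bibitem{JRS} J. Jelisiejew, R. Ramkumar and A. Sammartano, \emph{The Hilbert scheme of points on a threefold: broken Gorenstein structures and linkage}, arXiv:2409.17009.

\bibitem{Katz} S. Katz, \emph{The desingularization of $\Hilb^4\mathbb P^3$ and its Betti numbers}, Zero-dimensional schemes (Ravello, 1992), de Gruyter, 1994.

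\bibitem{LO} R. Laza and K. O'Grady, \emph{Birational geometry of the moduli space of quartic K3 surfaces}, Compos. Math. \textbf{155} (2019).

\bibitem{Looijenga} E. Looijenga, \emph{Compactifications defined by arrangements, II: locally symmetric varieties of type IV}, Duke Math. J. \textbf{119} (2003).

\bibitem{Ma} S. Ma, \emph{Mukai models and Borcherds products}, arXiv:1909.03946.

\bibitem{MS} E. Miller and B. Sturmfels, \emph{Combinatorial commutative algebra}, Grad. Texts in Math. \textbf{227}, Springer, 2005.

\bibitem{MP} M. Musta\c{t}\u{a} and M. Popa, \emph{Hodge filtration, minimal exponent, and local vanishing}, Invent. Math. \textbf{220} (2020).

\bibitem{SaitoMHM} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).

\bibitem{SaitoK} M. Saito, \emph{On Koll\'ar's conjecture}, Proc. Sympos. Pure Math. \textbf{52}, Part 2, Amer. Math. Soc., 1991.

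\bibitem{SaitoV} M. Saito, \emph{Hodge ideals and microlocal $V$-filtration}, arXiv:1612.08667.

\bibitem{Scala} L. Scala, \emph{Singularities of the isospectral Hilbert scheme}, arXiv:1510.03071.

\end{thebibliography}
\end{document}
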